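\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vr}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\cov}{\mathbf{Cov}}
\newcommand{\En}{\mathcal E}
\newcommand{\ah}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\e}{\mathrm e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The scaling limit of the $(\nabla+\Delta)$-model with convex potentials}
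\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the interface on $\Z^d$, $d\ge2$, with Hamiltonian $\sum_x V_1(\nabla\vr_x)+V_2(\Delta\vr_x)$. We prove that it rescales to the Gaussian free field whenever the potentials are even and convex, satisfy a doubling condition, and $V_1$ is coercive. No smoothness, strict convexity or bound on second derivatives is assumed. The convergence holds in infinite volume and in bounded Lipschitz domains, up to the regularity threshold of the limit. This answers, for such potentials, a question of Cipriani, Dan and Hazra, who treated the quadratic case. The choice $V_2=0$ is allowed, and covers the gradient models with potential $|t|^p$ for every $p\ge1$.
\end{abstract}
\maketitle

\section{Introduction}
A semiflexible membrane pays energy both for stretching and for bending. On the lattice it is described by heights $\vr=(\vr_x)_{x\in\Z^d}$ which vanish outside a finite set $\Lambda$ and have law
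\begin{equation}\label{eq:gibbs}
\prob_\Lambda(\mathrm d\vr)=\frac{\e^{-H(\vr)}}{Z_\Lambda}\prod_{x\in\Lambda}\mathrm d\vr_x,
\qquad H(\vr)=\sum_{x\in\Z^d}\big(V_1(\nabla\vr_x)+V_2(\Delta\vr_x)\big).
\end{equation}
Here $\nabla\vr_x=(\vr_{x+e_i}-\vr_x)_{i=1}^d$ and $\Delta\vr_x=\frac1{2d}\sum_{y\sim x}(\vr_y-\vr_x)$.

For quadratic potentials, \citet{CDH} proved that the scaling limit is the Gaussian free field (GFF). Their convergence takes place in $\mathcal C^\alpha_{loc}$, $\alpha<-d$, in infinite volume, and in $\mathcal H^{-s}(D)$, $s>d$, on smooth domains. The first of their open problems asks whether the limit is still the GFF for general convex $V_1,V_2$. Later work on the mixed model \citep{CDH20,Hwang} lets the coefficients depend on the volume, but remains Gaussian. \citet{Thoma} treats $V_1=0$ with uniformly convex $V_2$, which leads to a different limit.

More is known for gradient models, where $V_2=0$ and $V_1(\eta)=\sum_iU(\eta_i)$. When $0<c\le U''\le C$, convergence to the GFF was proved by \citet{NS} and \citet{GOS} in infinite volume, and by \citet{Miller} in planar domains. Representations as mixtures have given infinite volume limits for other potentials: see \citet{BS}, and \citet{AWsos} for the solid-on-solid model. The recent theorem of \citet{BCS} covers even, possibly non-convex, $U$ with bounded $U''$ and $U'(t)\ge ct$ for $t\ge0$. Those authors list finite volume, degenerate potentials and unbounded $U''$ among the cases they do not reach. For degenerate convex potentials such as $|t|^p$, $p>2$, there are fluctuation bounds \citep{MP,Dario} and a hydrodynamic limit \citep{Dario2}, but we know of no central limit theorem. Finally, the preprint \citet{OAI} treats the hard-core Lipschitz constraint on the triangular lattice.

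In this article we prove convergence to the GFF for even convex potentials with a doubling property, in all dimensions $d\ge2$. Two difficulties have to be overcome. The Laplacian term destroys the maximum principle and the random walk representation. Moreover the Hessian of $H$ may vanish on open sets, be unbounded, or exist only as a measure. To our knowledge the result is new for non-Gaussian mixed models even under uniform convexity, and it is also new for degenerate gradient models. It does not cover the non-convex and hard-core potentials just mentioned.

\section{Main results}
\subsection{The potentials}
Throughout, $d\ge2$. Let $\mathcal V$ be the class of even convex functions $U:\R\to[0,\infty)$ with $U(0)=0$ such that, for some $C$,
\[
U(2t)\le C(1+U(t)),\qquad t\in\R.
\]
It contains $0$, the functions $|t|^p$ and $(|t|-1)_+^p$ for $p\ge1$, and $\sqrt{1+t^2}-1$. Our basic example is \eqref{eq:gibbs} with
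\[
V_1(\eta)=\sum_{i=1}^dU(\eta_i)\quad\text{or}\quad V_1(\eta)=U(|\eta|),\qquad U\in\mathcal V\setminus\{0\},\quad V_2\in\mathcal V.
\]
The growth rates of $U$ and $V_2$ need not be related.

\subsection{Generalizations}
We allow $V_1$ to have any finite range. Write $B_r(x)=(x+[-r,r]^d)\cap\Z^d$, $B_r=B_r(0)$ and $(\tau_x\vr)_y=\vr_{x+y}$. Fix an integer $K\ge0$ and set
\[
H_x(\vr)=V_1\big((\nabla\vr_{x+y})_{y\in B_K}\big)+V_2(\Delta\vr_x),\qquad H_S=\sum_{x\in S}H_x,\qquad H=H_{\Z^d}.
\]
The following assumption is in force in the whole article.

\medskip\noindent\textbf{Assumption.} $V_2\in\mathcal V$. The function $V_1:(\R^d)^{B_K}\to[0,\infty)$ is convex, $V_1(-\eta)=V_1(\eta)$, $V_1(0)=0$, and for some $\Phi\in\mathcal V\setminus\{0\}$ and $C<\infty$,
\begin{equation}\label{eq:A}
\Phi(|\eta_0|)-C\le V_1(\eta)\le C+C\sum_{y\in B_K}\Phi(|\eta_y|).
\end{equation}

This includes the basic example. It also includes the quadratic Hamiltonians with higher powers of the Laplacian for which \citet{CDH} prove convergence.

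We rescale the field by multilinear interpolation:
\[
\Psi_N(x)=N^{\frac d2-1}\sum_{y\in\Z^d}\vr_y\,\mathsf t(Nx-y),\qquad \mathsf t(x)=\prod_{i=1}^d(1-|x_i|)_+,\qquad x\in\R^d.
\]
Let $\nabla_c$ denote the continuum gradient. Given a positive definite matrix $\ah$ and an open set $D$, the GFF $\Psi_D$ is the centered Gaussian random distribution on $\R^d$ with
\[
\var(\Psi_D,f)=\sup_{v\in C_c^\infty(D)}\Big\{2\int fv-\int\nabla_cv\cdot\ah\nabla_cv\Big\}.
\]
Its covariance is the Dirichlet Green's function of $-\nabla_c\cdot\ah\nabla_c$. One positive definite matrix $\ah$, depending only on $V_1$ and $V_2$, serves in all the statements below. It is constructed in Subsection~\ref{sec:matrix}. We write $\mathcal C^\alpha_{loc}$ for the local Besov--H\"older spaces on $\R^d$, as in \citet{FM}.

\subsection{Infinite volume}
Let $\Q_n$ be the law of $\tau_z\vr$, where $\vr$ has law $\prob_{B_{3n}}$ and $z$ is independent and uniform in $B_n$. In $d=2$ we regard infinite volume fields as defined up to an additive constant. We then normalize $\Psi_N$ and $\Psi_{\R^2}$ to vanish on a fixed $f_0\in C_c^\infty$ with $\int f_0=1$.

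\begin{theorem}[Scaling limit in infinite volume]\label{thm:inf}
The measures $\Q_n$ converge weakly to a translation invariant measure $\prob$. Under $\prob$, the field $\Psi_N$ converges in distribution to $\Psi_{\R^d}$ in $\mathcal C^\alpha_{loc}$ for every $\alpha<1-d/2$.
\end{theorem}

In the Gaussian case $\prob$ is the usual thermodynamic limit.

\subsection{Finite volume}
Call a finite set $\Lambda\subset\Z^d$ \emph{$\beta$-regular} if $|B_r(z)\setminus\Lambda|\ge\beta r^d$ for all $z\notin\Lambda$ and $r\ge1$. We say that $(\Lambda_N)$ \emph{approximates} an open set $D$ if:
\begin{itemize}
\item the sets $\Lambda_N\subset N\overline D$ are $\beta$-regular for a common $\beta>0$, and $|\Lambda_N|$ grows at most polynomially;
\item for each compact $D'\subset D$ we have $ND'\cap\Z^d\subset\Lambda_N$ for large $N$.
\end{itemize}
If $D$ is a bounded Lipschitz domain, the exterior cone condition shows that $ND\cap\Z^d$ approximates $D$. This remains true if a boundary layer of bounded thickness is removed, as is done by \citet{CDH}.

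\begin{theorem}[Scaling limit in finite volume]\label{thm:fin}
Let $(\Lambda_N)$ approximate a bounded Lipschitz domain $D$. Under $\prob_{\Lambda_N}$, the field $\Psi_N$ converges in distribution to $\Psi_D$ in $\mathcal C^\alpha_{loc}$ for every $\alpha<1-d/2$, and in $H^{-s}(\R^d)$ for every $s>d/2-1$. The field
\[
\Psi_N'=N^{-\frac{d+2}2}\sum_y\vr_y\,\delta_{y/N}
\]
has the same limit in $H^{-s}(\R^d)$ for every $s>d/2$.
\end{theorem}

The thresholds cannot be improved, because the GFF does not belong to $H^{1-d/2}_{loc}$ and a Dirac mass does not belong to $H^{-d/2}$. Tightness comes from the next result. It says that the covariance matrix is at most a constant times that of the discrete GFF. Under uniform convexity this would follow from the Brascamp--Lieb inequality.

\begin{theorem}[Covariance bound]\label{thm:cov}
For each $\beta>0$ there is $C$ such that for all $\beta$-regular $\Lambda$ and all $g:\Z^d\to\R^d$,
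\[
\E_\Lambda\Big[\Big(\sum_xg_x\cdot\nabla\vr_x\Big)^2\Big]\le C\sum_x|g_x|^2.
\]
\end{theorem}

\subsection{Idea of the proofs}
Following \citet{NS}, we use the representation of \citet{HS} to write a variance as the energy of a vector field $u$ on configuration space, and we homogenize that energy. It has two parts. One contains the Hessian of $H$, and the other contains the derivatives of $u$ with respect to the heights.

The Hessian controls $\nabla u$ only on average, and only near flat configurations. The second part of the energy carries this control to other configurations. The key point is that a configuration with energy $O(R^d)$ in a box of radius $R$ can be flattened at the center at a cost $O(R^d/\log R)$. This is negligible compared with the large deviation cost $R^d$, so we obtain coercivity with a weight that has all moments. The principle that fluctuations of the field compensate for a degenerate Hessian appears, in a dynamical form, in \citet{Dario}. Our choice of an annulus of low energy is the one familiar from hole-filling arguments in elliptic regularity.

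The matrix $\ah$ is a limit of Hessians of finite volume free energies. These were used as subadditive quantities by \citet{AW} in the uniformly convex case, in the tradition of \citet{DM}. The lower bound on the variance is a Cram\'er--Rao inequality. For the upper bound we find a scale at which $u$ is almost affine and use De Giorgi's cut-off argument. The two bounds together force a Stein kernel to concentrate, which yields a Gaussian limit as in \citet{Cha}.

\subsection{Outlook and open problems}
\begin{enumerate}
\item The doubling condition excludes superpolynomial growth and hard constraints. Is there a version of Lemma~\ref{lem:local} for those potentials?
\item We use evenness and zero boundary values for the moment bounds, so non-zero tilts are not treated. Neither is $d=1$, where annuli are disconnected.
\item The scale in Subsection~\ref{sec:upper} comes from the pigeonhole principle. A polynomial rate of convergence would need a further idea.
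\end{enumerate}

\paragraph{\emph{Structure of the article}} Sections~\ref{sec:inf} and~\ref{sec:fin} deduce Theorems~\ref{thm:inf} and~\ref{thm:fin} from Theorem~\ref{thm:cov} and two propositions. Section~\ref{sec:coer} proves Theorem~\ref{thm:cov} and the first proposition. Section~\ref{sec:hom} proves the second.

\paragraph{\emph{Notation}} Put $b=K+1$, so that $H_x$ depends only on the heights in $B_b(x)$. For lattice functions, $\la\cdot,\cdot\ra$ and $|\cdot|$ are the $\ell^2$ product and norm, and $(\rho_rh)_x$ is the average of $h$ over $B_r(x)$. Elements of $\R^\Lambda$ are extended by zero. We write $\partial_y=\partial/\partial\vr_y$, $\partial=(\partial_y)_y$ and $\partial_v=\sum_yv_y\partial_y$, and $D^2$ is the Hessian in the heights. The measure $\prob_T^\vr$ resamples the heights in $T$ with boundary condition $\vr$. The values of the constants $c,C>0$ can vary between occurrences.

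\section{Infinite volume case}\label{sec:inf}
\subsection{Setup}
For $L\ge2$, an \emph{$(L,q)$-observable} is a smooth function $F$ of the heights in $B_L$ which is invariant under adding a constant to $\vr$ and satisfies
\[
|F|+|\partial F|\le(L+\osc_{B_L}\vr)^q.
\]
Set $\bar F_M=|B_M|^{-1}\sum_{x\in B_M}F\circ\tau_x$, so that $\Q_MF=\E_{B_{3M}}\bar F_M$.

\begin{proposition}\label{prop:lln}
For each $q$ there is $C$ with the following property. For every $(L,q)$-observable $F$ there is a number $\mm(F)$ such that, for all $M\ge1$,
\begin{equation}\label{eq:rate}
|\Q_MF-\mm(F)|\le CL^CM^{-1/4}.
\end{equation}
Moreover, if $B_{4M}(z)\subset\Lambda$ and $|\Lambda|\le\exp(M^{1/4})$, then
\begin{equation}\label{eq:lln}
\|\bar F_M\circ\tau_z-\mm(F)\|_{L^2(\prob_\Lambda)}\le CL^CM^{-1/4}.
\end{equation}
\end{proposition}

For $g\in C_c^\infty(\R^d;\R^d)$ let $g_N(x)=N^{-d/2}g(x/N)$, $X_N(g)=\la g_N,\nabla\vr\ra$ and
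\[
\sigma_D^2(g)=\sup_{v\in C_c^\infty(D)}\Big\{2\int g\cdot\nabla_cv-\int\nabla_cv\cdot\ah\nabla_cv\Big\}.
\]

\begin{proposition}\label{prop:clt}
There is a positive definite matrix $\ah$, depending only on $V_1,V_2$, with the following property. Let $D$ be $\R^d$ or a bounded Lipschitz domain, and let $(\Lambda_N)$ approximate $D$. Then under $\prob_{\Lambda_N}$ the variable $X_N(g)$ converges in distribution to $\mathcal N(0,\sigma_D^2(g))$.
\end{proposition}

We record two consequences of Theorem~\ref{thm:cov}. Suppose $Y$ is a linear functional on $\R^\Lambda$ with $|Y(\vr)|\le A|\nabla\vr|$. Then $Y=\la g,\nabla\vr\ra$ for some $g$ with $|g|\le A$. Moments of linear functionals of a log-concave vector are comparable \citep{Borell}, so
\begin{equation}\label{eq:lin}
\|Y\|_{L^m(\prob_\Lambda)}\le C_mA,\qquad m<\infty.
\end{equation}
Next, each derivative of $\Psi_N$ is a convex combination of nearby values of $N^{d/2}\nabla\vr$. This gives
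\begin{equation}\label{eq:interp}
\|\nabla_c\Psi_N\|_{L^2(\R^d)}\le|\nabla\vr|,\qquad
\big|(\Psi_N,-\nabla_c\cdot g)-X_N(g)\big|\le C_gN^{-1}|\nabla\vr|.
\end{equation}

\subsection{Fluctuations of $(\Psi_N,f)$}
Boxes are regular with a common $\beta$, so \eqref{eq:lin} holds under $\Q_n$. Hence the laws of $\nabla\vr$ are tight, and by \eqref{eq:rate} they converge. The limit is translation invariant because of the random shift. If $d\ge3$, then \eqref{eq:lin} and the Sobolev inequality give $\Q_n[(\rho_r\vr)_0^2]\le Cr^{2-d}$. Since $\vr_x-(\rho_r\vr)_0$ is a function of the gradient, the laws of the heights converge too. This defines $\prob$. By Fatou's lemma, \eqref{eq:lin} holds under $\prob$ for local $Y$ satisfying the hypothesis on finitely supported $\vr$.

Fix $g$ and $t\in\R$. The real and imaginary parts of $F=\exp(\mathrm itX_N(g))$ are $(CN,q)$-observables, with $C,q$ independent of $N$. By \eqref{eq:rate}, $\prob F-\Q_nF\to0$ if $n=N^{C'}$ with $C'$ large. Now $\Q_n$ is a mixture of the measures $\prob_{B_{3n}(z)}$, $z\in B_n$. For every choice of $z_N\in B_n$, the boxes $B_{3n}(z_N)$ approximate $\R^d$. Proposition~\ref{prop:clt} therefore gives $\Q_nF\to\exp(-t^2\sigma^2_{\R^d}(g)/2)$.

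Every $f\in C_c^\infty$ with zero integral has the form $-\nabla_c\cdot g$ with $g\in C_c^\infty$. For such $f$, \eqref{eq:lin} and \eqref{eq:interp} now show that $(\Psi_N,f)$ converges in distribution to $(\Psi_{\R^d},f)$. This suffices in $d=2$. For $d\ge3$ and general $f$, subtract $\lambda^{-d}f(\cdot/\lambda)$. By \eqref{eq:lin}, \eqref{eq:interp} and the Sobolev inequality, this changes the variables by at most $C\lambda^{1-d/2}$ in $L^2$, uniformly in $N$. Then let $\lambda\to\infty$.

\subsection{Tightness in Besov--H\"older spaces}\label{sec:tight}
Write $f_{x,\lambda}=\lambda^{-d}f((\cdot-x)/\lambda)$. We use the following consequence of \citet[Theorem~1.1]{FM}. Let $\alpha'<0$. Suppose that, for each continuous compactly supported $f$,
\[
\|(\Psi_N,f_{x,\lambda})\|_{L^m}\le C\lambda^{\alpha'}
\]
uniformly in $N$, in $\lambda\in(0,1]$ and in $x$ in compact sets. Then $(\Psi_N)$ is tight in $\mathcal C^\alpha_{loc}$ for $\alpha<\alpha'-d/m$.

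For each ball $B$ and each finitely supported $\vr$ we have $\|\Psi_N\|_{H^1(B)}\le C_B|\nabla\vr|$. This follows from \eqref{eq:interp} together with the Sobolev inequality if $d\ge3$, or the Poincar\'e inequality and the normalization if $d=2$. So \eqref{eq:lin} gives
\[
\|(\Psi_N,f_{x,\lambda})\|_{L^m}\le C\|f_{x,\lambda}\|_{H^{-1}(\R^d)}\le C\lambda^{\alpha'}
\]
for every $m$ and every $\alpha'<1-d/2$. This completes the proof of Theorem~\ref{thm:inf}.\qed

\section{Finite volume case}\label{sec:fin}
\begin{proof}[Proof of Theorem~\ref{thm:fin}]
All the $\Psi_N$ are supported in one ball. Given $f\in C_c^\infty(\R^d)$, choose $g\in C_c^\infty$ with $-\nabla_c\cdot g=f$ on that ball. Then $\sigma_D^2(g)=\var(\Psi_D,f)$. By Proposition~\ref{prop:clt}, \eqref{eq:lin} and \eqref{eq:interp}, $(\Psi_N,f)$ converges in distribution to $(\Psi_D,f)$.

The Poincar\'e inequality gives $\|\Psi_N\|_{H^1}\le C|\nabla\vr|$, so tightness in $\mathcal C^\alpha_{loc}$ follows as in Subsection~\ref{sec:tight}. For distributions supported in a fixed ball, $\mathcal C^\alpha$ embeds continuously in $H^{-s}$ when $-s<\alpha$. This gives the convergence in $H^{-s}$.

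Finally, $|\widehat{\Psi_N'}(\theta)|\le CN^{-1}|\vr|\le C|\nabla\vr|$, so $\E_{\Lambda_N}|\widehat{\Psi'_N}(\theta)|^2\le C$ for all $\theta$. Since $\Psi_N=\Psi_N'*N^d\mathsf t(N\cdot)$, we get, with the normalization $\widehat{\mathsf t}(0)=1$,
\[
\E_{\Lambda_N}\|\Psi_N-\Psi_N'\|_{H^{-s}}^2\le C\int_{\R^d}\frac{|1-\widehat{\mathsf t}(\theta/N)|^2}{(1+|\theta|^2)^s}\,\mathrm d\theta .
\]
For $s>d/2$ this tends to zero by dominated convergence.
\end{proof}

\section{Coercivity and local averages}\label{sec:coer}
\subsection{Setup}
We first reduce to smooth potentials. For $\delta\in(0,1]$, convolve $V_1$ and $V_2$ with even smooth probability densities supported in balls of radius $\delta$, and subtract the values at the origin. The new potentials satisfy the Assumption with constants independent of $\delta$, and all their derivatives grow at most polynomially. For fixed $\Lambda$, the corresponding measures converge to $\prob_\Lambda$ as $\delta\to0$, in total variation and on functions of polynomial growth.

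\emph{From now on the potentials are smoothed, and all constants are uniform in $\delta$.} Theorem~\ref{thm:cov} and Proposition~\ref{prop:lln} for the original potentials follow by letting $\delta\to0$; the numbers $\mm(F)$ converge because \eqref{eq:rate} is uniform. We return to the smoothing for Proposition~\ref{prop:clt} in Subsection~\ref{sec:matrix}.

A non-zero function in $\mathcal V$ grows at least linearly and at most polynomially. Together with convexity this gives
\begin{equation}\label{eq:poly}
|\nabla\vr_x|\le C(1+H_x),\qquad H_x+|\partial H_x|\le C(1+\osc_{B_b(x)}\vr)^C.
\end{equation}

\begin{lemma}\label{lem:mom}
\begin{enumerate}
\item[(a)] Let $\nu\propto\e^{-\Pi}\prob_\Lambda$, where $\Pi$ is even and convex with $\Pi(0)=0$. Then $\E_\nu\e^{H_S/2}\le2^{|S+B_b|}$ for finite $S$. If $\Pi$ depends on $n$ heights, then $\E_\nu\e^{\Pi/2}\le2^n$.
\item[(b)] Under $\prob^\vr_{B_L}$, the oscillation over $B_{L+2b}$ has $L^m$ norm at most $C_m(L+\osc_{B_{L+2b}}\vr)^C$.
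\item[(c)] Let $G$ be a function of the heights in $B_L$, invariant under adding constants, with $|G|\le(L+\osc_{B_L}\vr)^q$. Then $\vr\mapsto\E_{B_L}^\vr G$ is an $(L+2b,q')$-observable, where $q'$ does not depend on $L$ or $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $A$ be $H_S$ or $\Pi$, and let $\phi\in\R^n$ be the heights on which it depends. Their density is $\e^{-A}h$, where $h$ is even and, by Pr\'ekopa's theorem, log-concave. Thus $h(\phi)\le h(\phi/2)$. Also $A(\phi/2)\le A(\phi)/2$. Hence
\[
\int\e^{-A(\phi)/2}h(\phi)\,\mathrm d\phi\le\int\e^{-A(\phi/2)}h(\phi/2)\,\mathrm d\phi=2^n.
\]
(b) Let $A=H_{B_{L+b}}$, as a function of the heights $\phi$ in $B_L$. From $A((\phi+\vr)/2)\le(A(\phi)+A(\vr))/2$ we get in the same way $\E^\vr_{B_L}\e^{A/2}\le2^{|B_L|}\e^{A(\vr)/2}$. Now use \eqref{eq:poly}.

(c) For $y\notin B_L$ we have $\partial_y\E^\vr_{B_L}G=-\cov^\vr_{B_L}(G,\partial_yH_{B_{L+b}})$. Apply (b) and \eqref{eq:poly}.
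\end{proof}

We need some standard facts on log-concave probability measures $\nu$ on $\R^n$. The Poincar\'e constant satisfies
\begin{equation}\label{eq:kls}
C_P(\nu)\le C\tr\cov(\nu)
\end{equation}
with a universal $C$ \citep{KLS,Bobkov}. For the measures of Lemma~\ref{lem:mom}(a), summing gradients along paths gives $C_P\le C|\Lambda|^3$.

Suppose next that $\nu\propto\e^{-A}$ with $A$ smooth and convex. For a vector field $u:\R^n\to\R^n$ set
\[
\En(u)=\E_\nu\Big[D^2A[u,u]+\sum_{x,y}(\partial_yu_x)^2\Big].
\]
The operator $\mathcal L=-\sum_y\partial_y^2+\partial A\cdot\partial$ is essentially self-adjoint on $C_c^\infty$. It satisfies Bochner's identity $\En(\partial U)=\E_\nu(\mathcal LU)^2$ and the bound $|\partial\e^{-t\mathcal L}G|\le\sup|\partial G|$; see \citet[Chapter~3]{BGL}. For smooth $G\in H^1(\nu)$ put $u^G=\partial\mathcal L^{-1}(G-\E_\nu G)$. Then
\begin{gather}
\cov_\nu(G,G')=\E_\nu[u^G\cdot\partial G'],\qquad \En(u^G)=\var_\nu G,\label{eq:hs}\\
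\E_\nu|u^G|^2\le C_P\var_\nu G,\qquad \|u^G\|_{L^4(\nu)}\le2C_P\sup|\partial G|.\label{eq:crude}
\end{gather}
For the last bound, write $u^G=\int_0^\infty\partial\e^{-t\mathcal L}G\,\mathrm dt$ and interpolate between the uniform bound and $\|\partial\e^{-t\mathcal L}G\|_{L^2}\le\e^{-t/C_P}\|\partial G\|_{L^2}$. Moreover, for every compactly supported Lipschitz vector field $w$,
\begin{equation}\label{eq:dual}
2\E_\nu[w\cdot\partial G]\le\var_\nu G+\En(w).
\end{equation}
Indeed, let $Y=w\cdot\partial A-\sum_y\partial_yw_y$. Integration by parts gives $\E_\nu[w\cdot\partial G]=\cov_\nu(G,Y)$ and $\E_\nu Y^2=\E_\nu[D^2A[w,w]+\sum\partial_xw_y\partial_yw_x]\le\En(w)$.

For the measures of Lemma~\ref{lem:mom}(a) we have $\sum_z\E_\nu e_z(u)\le\En(u)$, with equality if $\Pi=0$, where
\[
e_z(u)=D^2H_z[u,u]+|\partial u_z|^2.
\]

Since we have no pointwise bound on $D^2H_z$, we use the following substitute. If $B_b(z)\subset T$ and $G$ is bounded and Lipschitz, then
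\begin{equation}\label{eq:trace}
\E_T^\vr\big[|D^2H_z|\,G^2\big]\le\sum_{y\in B_b(z)}\E_T^\vr\big[2(\partial_yH)^2G^2+(\partial_yG)^2\big].
\end{equation}
To see this, note that by convexity the operator norm $|D^2H_z|$ is at most $\sum_{y\in B_b(z)}\partial_y^2H$. Then use $\E_T^\vr[G^2\partial_y^2H]=\E_T^\vr[G^2(\partial_yH)^2-2G\,\partial_yG\,\partial_yH]$.

\subsection{A local inequality}
Fix $\Theta$ so that $\Theta R^d-1\ge2(R^d+|B_{R+b}|)$ for all $R\ge1$.

\begin{lemma}\label{lem:local}
Given $\beta>0$, there are $R_0\ge4b$ and $C_0\ge1$ such that the following holds with $\omega(R)=\exp(C_0R^d/\log R)$. Let $x\in\Z^d$ and $R\ge R_0$. Assume one of the following:
\begin{itemize}
\item $\nu=\prob_\Lambda$ and $\Lambda$ is $\beta$-regular;
\item $B_R(x)\subset\Lambda$, and $\nu$ is as in Lemma~\ref{lem:mom}(a) with $\Pi$ independent of the heights in $B_R(x)$.
\end{itemize}
Then every locally Lipschitz $u:\R^\Lambda\to\R^\Lambda$ satisfies
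\[
\E_\nu\big[|\nabla u_x|^2;\ H_{B_R(x)}\le\Theta R^d\big]\le\omega(R)^{1/2}\sum_{z\in B_b(x)}\E_\nu e_z(u).
\]
\end{lemma}

\begin{proof}
Take $x=0$, and let $\mathcal O=\{\osc_{B_{3b}}\vr\le1\}$ be the set of configurations that are flat near the origin.

\emph{Step 1: flat configurations.} We show that
\begin{equation}\label{eq:flat}
\E_\nu\big[|\nabla u_0|^2;\mathcal O\big]\le C\sum_{z\in B_b}\E_\nu e_z(u).
\end{equation}
Let $T=B_b\cap\Lambda$; there are finitely many possibilities for this set. Let $f$ be $H_0$ as a function on $\R^T$, the other heights being zero. Let $\mathcal N$ be the linear space of those $m\in\R^T$ for which the unsmoothed $f$ vanishes on the line $\R m$. By \eqref{eq:A}, $\nabla m_0=0$ for $m\in\mathcal N$.

A convex function that is bounded on a line is invariant under translations along that line. Applied to $V_1$ and $V_2$, this shows that $f$ is $\mathcal N$-invariant both before and after smoothing. Evenness, convexity and compactness give $f\ge c\dist(\cdot,\mathcal N)-C$, uniformly in $\delta$. So there is $a\ge3$ such that, for $|w|\le1$ and every unit vector $m\perp\mathcal N$, the derivative of $t\mapsto f(w+tm)$ increases by at least $c$ on $|t|\le a-2$.

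Let $\Omega=(-a,a)^T$, and let $\zeta\in C_c^\infty(\Omega;[0,1])$ equal one on $[-a+1,a-1]^T$. Integrating the previous statement over $w\perp m$ gives
\[
|\nabla m_0|^2\le C\dist(m,\mathcal N)^2\le C\int_\Omega\zeta^2D^2f[m,m],\qquad m\in\R^T.
\]
Let $w:\Omega\to\R^T$ be Lipschitz, with mean $m$. Since $|\partial f|\le C$ on $\Omega$, integration by parts and the Poincar\'e inequality give
\[
\int_\Omega\zeta^2(\tr D^2f)|w-m|^2\le C\int_\Omega\big(|w-m|^2+|\partial w|^2\big)\le C\int_\Omega|\partial w|^2.
\]
The last two displays imply
\begin{equation}\label{eq:cube}
\int_\Omega|\nabla w_0|^2\le C\int_\Omega\big(D^2f[w,w]+|\partial w|^2\big).
\end{equation}

Let $\mathcal O_s=\{|\vr_y-s|<a\text{ for all }y\in B_{3b}\}$. Here $s$ ranges over $\Z$ if $T=B_b$, and $s=0$ otherwise. These events cover $\mathcal O$ with bounded overlap. Conditionally on $\mathcal O_s$ and on the heights outside $T$, the density of $\vr|_T-s$ on $\Omega$ is bounded above and below, and $H_0=f(\vr|_T-s)$. So \eqref{eq:cube} gives \eqref{eq:flat}.

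\emph{Step 2: flattening.} Freeze the heights outside $B_{R/2}\cap\Lambda$. For large $R$ the conditional law $\nu'$ has density proportional to $\exp(-H_{B_R})$. Let $\mathcal K_j=\{H_{B_R}\le j\Theta R^d\}$ for $j=1,2$. We claim that
\begin{equation}\label{eq:flatten}
\nu'(\mathcal K_1)\le\e^{CR^d/\log R}\,\nu'(\mathcal O\cap\mathcal K_2).
\end{equation}

Fix an integer $\lambda\ge5$ with $\beta(\lambda-4)^d\ge3^d+1$, and let $\vr\in\mathcal K_1$. By \eqref{eq:poly}, $\sum_{B_R}|\nabla\vr_y|\le CR^d$. There are at least $c\log R$ powers $r$ of $\lambda$ in $[R^{d/(d+1)},R/\log R]$, and the annuli $A=B_{\lambda r}\setminus B_r$ are disjoint. So one of them satisfies
\begin{equation}\label{eq:ann}
r^d+H_A(\vr)\le CR^d/\log R.
\end{equation}
If $B_{4r}\subset\Lambda$, let $s$ be the integer part of the mean of $\vr$ on $A$. Otherwise let $s=0$; in that case regularity gives $|A\setminus\Lambda|\ge r^d$. In both cases,
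\begin{equation}\label{eq:orlicz}
\sum_{y\in A}\Phi\Big(\frac{\vr_y-s}r\Big)\le Cr^d+\frac C{r^d}\sum_{y,z\in A}\Phi\Big(\frac{\vr_y-\vr_z}r\Big)\le C(r^d+H_A).
\end{equation}
The first inequality follows from Jensen's inequality and doubling. For the second, consider first a box with sides comparable to $r$, and join each pair of points by a coordinate path. The paths have length at most $Cr$ and use each edge at most $Cr^{d+1}$ times. Jensen's inequality, doubling and \eqref{eq:A} give the bound for the box. The annulus is a union of $2d$ such boxes. Since $d\ge2$, any two are linked by a chain of overlaps of size at least $cr^d$, and doubling extends the bound to $A$.

Choose $\vartheta:\Z^d\to[R^{-d-1},1]$ equal to $R^{-d-1}$ on $B_{2r}$ and to $1$ outside $B_{3r}$, with first and second differences bounded by $C/r$ and $C/r^2$. Put
\[
\tilde\vr=s+\vartheta(\vr-s).
\]
This leaves the frozen heights unchanged, and $\tilde\vr\in\mathcal O$ for large $R$. If $\vartheta$ is constant on $B_b(z)$, then $H_z(\tilde\vr)\le H_z(\vr)$ by convexity. The other sites $z$ lie in $A'=B_{3r+b}\setminus B_{2r-b}$. Since $|\nabla\tilde\vr_y|\le|\nabla\vr_y|+C|\vr_y-s|/r$, the $V_1$ terms of $H_{A'}(\tilde\vr)$ sum to at most $C(r^d+H_A(\vr))$, by \eqref{eq:A} and \eqref{eq:orlicz}.

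For the $V_2$ terms we start from
\[
|\Delta\tilde\vr_z|\le|\Delta\vr_z|+\frac Cr\sum_{y\in B_1(z)}|\nabla\vr_y|+\frac C{r^2}|\vr_z-s|.
\]
Let $\mathsf g$ be the lattice fundamental solution, so that $\Delta\mathsf g=\delta_0$ and $|\nabla\mathsf g_y|\le C(1+|y|)^{1-d}$ \citep[Chapter~4]{LL}. After adding a constant, $|\mathsf g|\le Cr^{2-d}$ on $B_r\setminus B_{r/8}$. Let $k_1$ be $\mathsf g$ times a smooth cut-off between $B_{r/4}$ and $B_{r/3}$, and let $k_2=\delta_0-\Delta k_1$. Both kernels are supported in $B_{r/2}$, and
\[
\|\nabla k_1\|_{\ell^1}\le Cr,\quad \|k_1\|_{\ell^1}\le Cr^2,\quad \|k_2\|_{\ell^\infty}\le Cr^{-d},\quad
\vr-s=k_1*\Delta\vr+k_2*(\vr-s).
\]
Recall that $R^d\le r^{d+1}$. Hence on $A'+B_1$ we have $|k_2*\nabla\vr|\le Cr^{-d}R^d\le Cr$ pointwise. By \eqref{eq:orlicz} we also have $|k_2*(\vr-s)|\le Cr^{1-d}R^d\le Cr^2$ there. Consequently, for some probability kernel $k$ supported in $B_{r/2}$,
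\[
|\Delta\tilde\vr_z|\le C+C\sum_yk(z-y)|\Delta\vr_y|,\qquad z\in A'.
\]
By Jensen's inequality and doubling, the $V_2$ terms also sum to at most $C(r^d+H_A(\vr))$.

In view of \eqref{eq:ann}, we have shown that $H_{B_R}(\tilde\vr)\le H_{B_R}(\vr)+CR^d/\log R$. In particular $\tilde\vr\in\mathcal K_2$ for large $R$. There are at most $R^C$ possible pairs $(r,s)$, because $s$ is within $CR^d$ of a frozen height. For a fixed pair, the map $\vr\mapsto\tilde\vr$ is affine and injective. Its Jacobian is at least $R^{-(d+1)|B_{3r}|}\ge\e^{-CR^d/\log R}$, where we used $r\le R/\log R$ and $d\ge2$. Changing variables and summing over $(r,s)$ proves \eqref{eq:flatten}.

\emph{Step 3: conclusion.} We may assume $\nu'(\mathcal K_1)>0$. The set $\mathcal K_2$ is convex and has diameter at most $R^C$. Let $m$ be the $\nu'$-mean of $\nabla u_0$ on $\mathcal K_2$. By \eqref{eq:kls} applied to $\nu'(\cdot\mid\mathcal K_2)$,
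\[
I:=\int_{\mathcal K_2}|\nabla u_0-m|^2\,\mathrm d\nu'\le R^C\sum_{z\in B_b}\int e_z(u)\,\mathrm d\nu'.
\]
By \eqref{eq:flatten},
\[
\int_{\mathcal K_1}|\nabla u_0|^2\,\mathrm d\nu'\le2I+2|m|^2\nu'(\mathcal K_1)
\le2I+4\e^{CR^d/\log R}\Big(I+\int_{\mathcal O}|\nabla u_0|^2\,\mathrm d\nu'\Big).
\]
Integrate over the frozen heights and apply \eqref{eq:flat}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cov}}
Call a pair $(x,R)$ \emph{bad} if $H_{B_R(x)}>\Theta R^d-1$. Suppose the boxes $B_R(x_1),\dots,B_R(x_n)$ are disjoint. For the measures of Lemma~\ref{lem:mom}(a), Markov's inequality and the choice of $\Theta$ give
\begin{equation}\label{eq:peierls}
\nu\big((x_i,R)\text{ is bad for all }i\le n\big)\le\e^{-nR^d}.
\end{equation}
Let $R_x$ be the least integer $R\ge R_0$ with $H_{B_R(x)}\le\Theta R^d$, and set
\[
W_x=\omega(R_x).
\]
By \eqref{eq:peierls}, $\nu(R_x>R)\le\e^{-R^d}$ for $R\ge R_0$. So all moments of $W_x$ are bounded, uniformly in $x$ and $\nu$. By \eqref{eq:poly},
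\begin{equation}\label{eq:W}
|\nabla\vr_x|+\sum_{y\in B_{2b}(x)}(\partial_yH)^2\le CW_x.
\end{equation}
Now let $\Lambda$ be regular. Split according to the value of $R_x$, apply Lemma~\ref{lem:local}, and use $\sum_R\omega(R)^{-1/2}<\infty$. This gives
\begin{equation}\label{eq:coer}
\sum_x\E_\Lambda\big[W_x^{-1}|\nabla u_x|^2\big]\le C\,\En(u).
\end{equation}
The variable $X=\la g,\nabla\vr\ra$ is centered by symmetry. By \eqref{eq:hs}, \eqref{eq:coer} and the Cauchy--Schwarz inequality,
\[
\E_\Lambda X^2=\E_\Lambda\la g,\nabla u^X\ra\le C\Big(\sum_x|g_x|^2\,\E_\Lambda W_x\Big)^{1/2}(\E_\Lambda X^2)^{1/2}.
\]
This proves the theorem.\qed

\subsection{Proof of Proposition~\ref{prop:lln}}
By Lemma~\ref{lem:mom}(a), the $L^m$ norms of all translates of $F$ and $\partial F$ are at most $C_mL^C$. We may therefore assume that $M\ge L$ and that $M$ is large. Take $z=0$, and let $\Lambda$ be as in \eqref{eq:lln}. We interpolate between $\prob_\Lambda$ and $\prob_{B_{3M}}$ by gradually pinning a layer. Set
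\[
\Sigma=B_{3M+2b}\setminus B_{3M},\qquad \Pi=\sum_{y\in\Sigma}\vr_y^2,\qquad \nu_t\propto\e^{-t\Pi}\prob_\Lambda\quad(t\ge0).
\]

We first bound the variance. Let $u=u^{\bar F_M}$ for the measure $\nu_t$. Since $F$ is invariant under adding constants,
\[
|u\cdot\partial\bar F_M|\le M^{-d}\sum_{x\in B_{2M}}Y_x|\nabla u_x|,\qquad \|Y_x\|_{L^4(\nu_t)}\le CL^C.
\]
The second case of Lemma~\ref{lem:local} gives
\[
\sum_{x\in B_{2M}}\E_{\nu_t}\big[W_x^{-1}|\nabla u_x|^2;R_x\le M\big]\le C\En(u).
\]
On $\{R_x>M\}$ we use instead \eqref{eq:crude} and \eqref{eq:peierls}. With \eqref{eq:hs} and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{eq:varF}
(\var_{\nu_t}\bar F_M)^{1/2}\le CL^C\big(M^{-d/2}+\e^{-M^d/4}|\Lambda|^{3/2}\big)\le CL^CM^{-d/2}.
\end{equation}

We now follow the mean. We have $\frac{\mathrm d}{\mathrm dt}\E_{\nu_t}\bar F_M=-\cov_{\nu_t}(\bar F_M,\Pi)$ and $\frac{\mathrm d}{\mathrm dt}\E_{\nu_t}\Pi=-\var_{\nu_t}\Pi$. Hence, for $s<t$,
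\[
|\E_{\nu_t}\bar F_M-\E_{\nu_s}\bar F_M|\le CL^CM^{-d/2}\big((t-s)\E_{\nu_s}\Pi\big)^{1/2}.
\]
Lemma~\ref{lem:mom}(a) gives $\E_{\nu_0}\Pi\le C|\Lambda|^3$ and $s\E_{\nu_s}\Pi\le C|\Sigma|\le CM^{d-1}$. Put $t_*=\exp(M^{1/4})$. Divide $[0,t_*]$ into $[0,|\Lambda|^{-3}]$ and at most $CM^{1/4}$ intervals $[s,t]$ with $t\le2s$. Summing over them,
\[
|\E_{\nu_{t_*}}\bar F_M-\E_\Lambda\bar F_M|\le CL^CM^{-1/4}.
\]

The function $\E^\vr_{B_{3M}}\bar F_M$ depends only on $\vr|_\Sigma$, and it equals $\Q_MF$ when $\vr|_\Sigma=0$. By Lemma~\ref{lem:mom}(c) it differs from that value by at most $C\sqrt\Pi\,(M+\sqrt\Pi)^C$. By Lemma~\ref{lem:mom}(a), the $\nu_{t_*}$-expectation of this error is at most $CM^Ct_*^{-1/2}$. Together with \eqref{eq:varF}, this proves \eqref{eq:lln} with $\Q_MF$ in place of $\mm(F)$.

Apply this to $\Lambda=B_{3n}$ with $M^2\le n\le M^4$, and average over $z\in B_n$. We get
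\[
|\Q_nF-\Q_MF|\le CL^C(M^{-1/4}+M/n)\le CL^CM^{-1/4}.
\]
Iterating along $M,M^2,M^4,\dots$ shows that $\mm(F)=\lim_n\Q_nF$ exists and satisfies \eqref{eq:rate}. Then \eqref{eq:lln} follows.\qed

\section{Homogenization}\label{sec:hom}
This section proves Proposition~\ref{prop:clt}.

\subsection{The effective matrix}\label{sec:matrix}
For a cube $Q$ let $Q^\circ=\{y:B_b(y)\subset Q\}$, and define
\[
F_Q(\vr)=-\log\int\e^{-H_Q}\prod_{y\in Q^\circ}\mathrm d\vr_y.
\]
Every term of $H$ that involves a height in $Q^\circ$ belongs to $H_Q$. For any $v:\Z^d\to\R$, translating the integration variables along $v$ gives
\begin{equation}\label{eq:hess}
\partial_vF_Q=\E^\vr_{Q^\circ}\partial_vH_Q,\qquad
D^2F_Q[v,v]=\E^\vr_{Q^\circ}D^2H_Q[v,v]-\var^\vr_{Q^\circ}(\partial_vH_Q).
\end{equation}
By Pr\'ekopa's theorem, $D^2F_Q\ge0$. Applying \eqref{eq:dual} to $G=-\partial_vH_Q$, we find that for compactly supported Lipschitz $w:\R^{Q^\circ}\to\R^{Q^\circ}$,
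\begin{equation}\label{eq:cell}
D^2F_Q[v,v]\le\E^\vr_{Q^\circ}\Big[D^2H_Q[v+w,v+w]+\sum_{y,z\in Q^\circ}(\partial_yw_z)^2\Big].
\end{equation}

Let $\pi_p(x)=p\cdot x$, and let $Q_L=\{0,\dots,L-1\}^d$ for $L\ge4b$ a power of two. Define symmetric matrices by
\[
p\cdot A_Q(\vr)p=|Q|^{-1}D^2F_Q[\pi_p,\pi_p],\qquad a_L(\vr)=\E^\vr_{B_{3L}}A_{Q_L}.
\]
By \eqref{eq:hess}, \eqref{eq:trace} with $G=1$, and Lemma~\ref{lem:mom}(b), the function $\E^\vr_{B_{2L}}A_{Q_L}$ is polynomially bounded. It depends only on the heights in $B_{3L}$. By Lemma~\ref{lem:mom}(c), the entries of $a_L$ are therefore $(4L,q)$-observables, with $q$ independent of $L$ and $\delta$. Put $\ah_L^\delta=\mm(a_L)$. The same two formulas and Lemma~\ref{lem:mom}(a) give $0\le\ah_L^\delta\le C$.

Divide $Q_{2L}$ into $2^d$ translates $Q$ of $Q_L$. Then $\exp(-F_{Q_{2L}})$ is an integral of $\exp(-\sum_QF_Q)$ over the remaining heights. Differentiating as in \eqref{eq:hess} and dropping the variance gives
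\[
A_{Q_{2L}}\le2^{-d}\sum_Q\E^\vr_{Q_{2L}^\circ}A_Q.
\]
Hence $\ah^\delta_{2L}\le\ah^\delta_L$. Fix a sequence $\delta_n\to0$ along which $\ah_L^{\delta_n}$ has a limit $\ah_L$ for every $L$. The $\ah_L$ decrease, and we define
\[
\ah=\lim_{L\to\infty}\ah_L.
\]

\begin{remark}
Suppose $V_1$ is a quadratic form. Then $\partial_{\pi_p}H_Q$ does not depend on the heights in $Q^\circ$, whatever $V_2$ is, so $p\cdot\ah p=2V_1(p,\dots,p)$. For the Hamiltonians of \citet{CDH} with $\kappa_1=1$ this gives $\ah=(2d)^{-1}I$, in agreement with their normalization.
\end{remark}

Now fix $D$, $(\Lambda_N)$ and $g$. For each $N$ choose $\delta=\delta(N)$ among the $\delta_n$ so small that:
\begin{itemize}
\item smoothing changes $\prob_{\Lambda_N}$ by at most $1/N$ in total variation;
\item $|\ah_L^\delta-\ah_L|\le1/N$ for all $L\le N$.
\end{itemize}
It suffices to prove the proposition for these smoothed measures. We write $\E$ for their expectation, $X=X_N(g)$ and $\sigma^2=\sigma_D^2(g)$.

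\subsection{Lower bound on the variance}
\begin{lemma}\label{lem:lower}
We have $\liminf_N\E X^2\ge\sigma^2$, and $\ah$ is positive definite.
\end{lemma}
\begin{proof}
Fix $L$ and $v\in C_c^\infty(D)$, and let $v_N=N^{1-d/2}v(\cdot/N)$. Tile $\Z^d$ by translates $Q=x_Q+Q_L$, and keep those for which $Q+B_b$ meets the support of $v_N$. Let $\mathcal F$ be generated by the heights outside their interiors $Q^\circ$. Given $\mathcal F$, these interiors are independent. Set
\[
Y=\E[\partial_{v_N}H\mid\mathcal F]=\sum_Q\partial_{v_N}F_Q.
\]

Integration by parts gives $\E Y^2=\E[Y\partial_{v_N}H]=\sum_Q\E D^2F_Q[v_N,v_N]$. On $Q+B_b$, the function $v_N$ is affine with slope $N^{-d/2}\nabla_cv(x_Q/N)$, up to an error $O_L(N^{-1-d/2})$. Also $\E|D^2F_Q|\le C_L$ by \eqref{eq:hess} and \eqref{eq:trace}. Hence
\[
\E Y^2=\frac{L^d}{N^d}\sum_Q\nabla_cv(x_Q/N)\cdot\E[a_L\circ\tau_{x_Q}]\,\nabla_cv(x_Q/N)+O_L(N^{-1}).
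\]
By \eqref{eq:lln} with $M=\lfloor\sqrt N\rfloor$, the average of this expression over the $L^d$ shifts of the tiling tends to $\int\nabla_cv\cdot\ah_L\nabla_cv$.

The coefficient of each height in $X$ is $O(N^{-1-d/2})$. Conditional independence and Lemma~\ref{lem:mom}(a) therefore give $\E\var(X\mid\mathcal F)\le C_LN^{-2}$. Moreover $\E(\partial_{v_N}H)^2=\E D^2H[v_N,v_N]\le C$. It follows that
\[
\E[XY]=\E[X\partial_{v_N}H]+o(1)=\la g_N,\nabla v_N\ra+o(1)=\int g\cdot\nabla_cv+o(1).
\]
Now use $\E X^2\ge2\E[XY]-\E Y^2$ and average over the shifts. Letting $N\to\infty$, then $L\to\infty$, and optimizing over $v$ proves the first claim.

By Theorem~\ref{thm:cov}, it follows that $\sigma^2_{\R^d}(g)\le C\|g\|_{L^2}^2$ for every $g$. The choice $g=\nabla_cv/C$ gives $\int\nabla_cv\cdot\ah\nabla_cv\ge C^{-1}\int|\nabla_cv|^2$ for all $v\in C_c^\infty(\R^d)$. Thus $\ah\ge C^{-1}I$.
\end{proof}

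\subsection{Upper bound on the variance}\label{sec:upper}
Let $\Gamma=\la g_N,\nabla u^X\ra$. By \eqref{eq:hs}, $\E\Gamma=\E X^2$.

\begin{lemma}\label{lem:upper}
For any random variables $\Xi=\Xi_N$ with $|\Xi|\le2$,
\[
\E\Gamma\ge\E[2\Xi\Gamma-\Xi^2\sigma^2]-o(1).
\]
\end{lemma}

\begin{proof}
For random lattice functions write $\|h\|^2=\E\sum_x|h_x|^2$.

\emph{Step 1: removing rare configurations.} Set
\[
R_*=\big\lceil(\log N\sqrt{\log\log N})^{1/d}\big\rceil,\qquad \ell=\lceil\omega(R_*)^2\rceil.
\]
Then $\log\ell\asymp\log N/\sqrt{\log\log N}$. So $\ell=N^{o(1)}$, while $\ell$ grows faster than any power of $\log N$. Let $\mathcal G$ be the event that no pair $(x,R_*)$ is bad and that, for all $z$ and $R_0\le R<R_*$,
\[
\#\{x\in B_\ell(z):(x,R)\text{ is bad}\}\le(2R+1)^dn_R,\qquad n_R=\lceil\e^2|B_\ell|\e^{-R^d}+\ell\rceil.
\]
Split $B_\ell(z)$ into residue classes modulo $2R+1$. By \eqref{eq:peierls}, a given class contains $n_R$ bad sites with probability at most $\binom{|B_\ell|}{n_R}\e^{-n_RR^d}\le\e^{-\ell}$. Only polynomially many $x$ and $z$ are relevant. Hence the probability of $\mathcal G^c$ decays faster than any power of $N$.

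On $\mathcal G$ the heights are polynomially bounded. By \eqref{eq:poly}, there is $C_1$ such that each $H_S$ changes by at most $1$ when a point of $\mathcal G$ is moved by at most $2N^{-C_1}$. Put
\[
\chi=\big(1-N^{C_1}\dist(\vr,\mathcal G)\big)_+,\qquad u=\chi u^X.
\]
If $\vr$ is in the support of $\chi$ and $R_x(\vr)>R\ge R_0$, then $(x,R)$ is bad for the nearby point of $\mathcal G$. So on that support,
\begin{equation}\label{eq:good}
W_x\le\ell,\qquad (\rho_\ell W)_x\le C+C\sum_{R_0\le R<R_*}\omega(R+1)R^d(\e^{-R^d}+\ell^{1-d})\le C
\end{equation}
for all $x$. By \eqref{eq:crude}, $\|u^X\|_{L^4}\le N^C$. H\"older's inequality and Theorem~\ref{thm:cov} then give
\begin{equation}\label{eq:cut}
\En(u)\le\E\Gamma+o(1)\le C,\qquad \E|\Gamma-\la g_N,\nabla u\ra|=o(1).
\end{equation}
Let $\bar u=\rho_\ell u$. By the Cauchy--Schwarz inequality,
\[
|\nabla\bar u_x|^2\le(\rho_\ell W)_x\,|B_\ell|^{-1}\sum_{y\in B_\ell(x)}W_y^{-1}|\nabla u_y|^2.
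\]
So \eqref{eq:coer}, \eqref{eq:good} and \eqref{eq:cut} imply
\begin{equation}\label{eq:bounds}
\|\nabla u\|^2\le C\ell,\qquad \|\nabla\bar u\|^2\le C,\qquad \|\partial u\|^2\le C.
\end{equation}

\emph{Step 2: choosing a scale.} Let $\gamma$ be a large even integer. The exponents in the factors $L^C$ below will not depend on $\gamma$. Let $L_0$ be the least power of two above $\ell^4$, and let $L_{j+1}=L_j^{5\gamma}$. The intervals $[L_j^{1/2},L_j^{2\gamma}]$ are disjoint, and the number of $j$ with $L_j^\gamma\le\sqrt N$ tends to infinity.

Let $\mu(\mathrm d\theta)=\E|\widehat{\nabla\bar u}(\theta)|^2\,\mathrm d\theta$ on $[-\pi,\pi]^d$. Its total mass is bounded by \eqref{eq:bounds}. By the pigeonhole principle we can choose $L=L(N)$ among the $L_j$ such that $M:=L^\gamma\le\sqrt N$ and
\begin{equation}\label{eq:pigeon}
\mu\big(M^{-2}\le|\theta|\le L^{-1/2}\big)=o(1),\qquad
\sum_{\sqrt L\le|y-z|\le M^2}\E(\partial_yu_z)^2=o(1).
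\end{equation}
Define a local slope, a local mean and a remainder by
\[
P=\rho_M\nabla\bar u,\qquad s=\rho_L\bar u,\qquad h^x_z=u_z-s_x-(z-x)\cdot P_x.
\]
The kernel of $\nabla\rho_M$ has $\ell^1$ norm at most $C/M$, so $\|P\|\le C$ and $\|\partial P\|\le C/M$. We claim that
\begin{gather}
L^{-d}\sum_x\sum_{z\in B_{2L}(x)}\E\big[W_z(h^x_z)^2+|\partial h^x_z|^2\big]=o(L^2),\label{eq:affine}\\
\sum_x\sum_{y\in B_L(x)}\E(\partial_ys_x)^2=o(1).\label{eq:mean}
\end{gather}

For $z\in B_{3L}$, the function $\bar u_{\cdot+z}-\bar u-z\cdot P$ is obtained from $\bar u$ by the Fourier multiplier
\[
\e^{\mathrm i\theta\cdot z}-1-\widehat\rho_M(\theta)\sum_jz_j(\e^{\mathrm i\theta_j}-1).
\]
Its modulus divided by $L|\theta|$ is always bounded. This ratio is at most $C/M$ if $|\theta|\le M^{-2}$. It is at most $CL^{-1/2}$ if $|\theta|\ge L^{-1/2}$, since $|\widehat\rho_M(\theta)|\le C/(M|\theta|)$. By \eqref{eq:pigeon},
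\[
\sup_{z\in B_{3L}}\|\bar u_{\cdot+z}-\bar u-z\cdot P\|=o(L).
\]
Averaging over $z\in B_L$ gives $\|s-\bar u\|=o(L)$. Therefore $\bar h^x_z=\bar u_z-s_x-(z-x)\cdot P_x$ satisfies
\[
L^{-d}\sum_x\sum_{z\in B_{3L}(x)}\E(\bar h^x_z)^2=o(L^2).
\]
Now write $h^x=(u-\rho_\ell\bar u)+\rho_\ell\bar h^x$. The first term contributes at most $C\ell\cdot\ell^2\|\nabla u\|^2\le C\ell^4$ to the weighted sum in \eqref{eq:affine}. For the second, Jensen's inequality and \eqref{eq:good} give
\[
\sum_{z\in B_{2L}(x)}W_z(\rho_\ell\bar h^x)_z^2\le C\sum_{z\in B_{3L}(x)}(\bar h^x_z)^2.
\]
The derivative terms in \eqref{eq:affine} contribute $O(1)$. This proves \eqref{eq:affine}.

For \eqref{eq:mean}, write $\partial_ys_x=\sum_zk(x-z)\partial_yu_z$, where $k$ is a probability kernel supported in $B_{2L}$ and bounded by $CL^{-d}$. Separating the sites $z$ with $|y-z|<\sqrt L$, we get for $y\in B_L(x)$
\[
(\partial_ys_x)^2\le C\sum_zk(x-z)(\partial_yu_z)^2\big(L^{-d/2}+\mathbf 1_{\{\sqrt L\le|y-z|\le M^2\}}\big).
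\]
Summing and using \eqref{eq:pigeon} proves \eqref{eq:mean}.

\emph{Step 3: freezing the slope.} Let $\Lambda'=\{x:B_{4L}(x)\subset\Lambda_N\}$. For $x\in\Lambda'$ put $\tilde P_x=\E^\vr_{B_{3L}(x)}P_x$, and for other $x$ put $\tilde P_x=P_x$.

Fix $x\in\Lambda'$ and the heights outside $B_{3L}(x)$. If $P_x$ does not vanish identically on this fibre, then the fibre meets the support of $\chi$. By \eqref{eq:W} and \eqref{eq:good}, it then contains a configuration with gradients at most $C\ell$. By Lemma~\ref{lem:mom}(b) and \eqref{eq:kls}, the conditional Poincar\'e constant is at most $L^C$. The conditional fourth moments of $\partial_yH$, $y\in B_{2L}(x)$, obey the same bound. Hence
\begin{equation}\label{eq:freeze}
\|\tilde P-P\|\le L^C/M.
\end{equation}
For $y\in B_{2L}$ we also get $\sum_{x\in\Lambda'}\E[(\partial_{x+y}H)^4(|\tilde P_x|^2+|P_x|^2)]\le L^C$. By the Cauchy--Schwarz inequality,
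\begin{equation}\label{eq:freeze2}
\sum_{x\in\Lambda'}\E\big[(\partial_{x+y}H)^2|\tilde P_x-P_x|^2\big]\le L^C/M.
\end{equation}

\emph{Step 4: comparison with the cell problems.} Write $a^x=a_L\circ\tau_x$. We show that
\begin{equation}\label{eq:liminf}
\sum_{x\in\Lambda'}\E[\tilde P_x\cdot a^x\tilde P_x]\le\En(u)+o(1).
\end{equation}
Fix $\eps\in(0,1/4)$. For $x\in\Lambda'$ let $Q=x+Q_L$. Choose $\zeta:\Z^d\to[0,1]$, supported in $Q^\circ$, equal to one at distance at least $\eps L$ from $Q^c$, and with differences at most $C/(\eps L)$. The slope $\tilde P_x$ does not depend on the heights in $B_{3L}(x)$. So we may apply \eqref{eq:cell} with $v=\pi_{\tilde P_x}$ and $w=\zeta h^x$. The left side of \eqref{eq:liminf} is then at most
\begin{equation}\label{eq:form}
L^{-d}\sum_{x\in\Lambda'}\sum_{z\in x+Q_L}\E\Big[D^2H_z[v+w,v+w]+\sum_{y\in x+Q_L}(\partial_yh^x_z)^2\Big].
\end{equation}
On $B_b(z)$ we have, up to an additive constant,
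\[
v+w=\zeta_zu+(1-\zeta_z)\pi_{P_x}+\pi_{\tilde P_x-P_x}+(\zeta-\zeta_z)h^x.
\]
Also $\partial_yh^x_z=\partial_yu_z-\partial_ys_x-(z-x)\cdot\partial_yP_x$. The leading terms $\zeta_zu$ and $\partial_yu_z$ together contribute at most $\En(u)$ to the non-negative quadratic form \eqref{eq:form}. We evaluate the form on each remaining term, using \eqref{eq:trace} and \eqref{eq:W} for the first three.
\begin{itemize}
\item The term $(1-\zeta_z)\pi_{P_x}$ lives on a layer covered by $C\eps(L/\ell)^d$ translates of $B_\ell$. By \eqref{eq:good} it contributes at most $C\eps\|P\|^2+C\|\partial P\|^2\le C\eps+o(1)$.
\item The term $\pi_{\tilde P_x-P_x}$ contributes at most $L^C/M+C\|\partial P\|^2$ by \eqref{eq:freeze2}. This is $o(1)$ for large $\gamma$.
\item The term $(\zeta-\zeta_z)h^x$ contributes $(\eps L)^{-2}o(L^2)=o(1)$ by \eqref{eq:affine}.
\item The terms $\partial_ys_x$ and $(z-x)\cdot\partial_yP_x$ contribute $o(1)+CL^2/M^2=o(1)$ by \eqref{eq:mean}.
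\end{itemize}
By the triangle inequality, \eqref{eq:form} is at most $\En(u)+C\sqrt\eps+o(1)$. Since $\eps$ is arbitrary, \eqref{eq:liminf} follows.

\emph{Step 5: averaging the coefficients.} Fix $v\in C_c^\infty(D)$ and set $\xi_x=N^{-d/2}\nabla_cv(x/N)$. For large $N$, the sites within distance $4M$ of the support of $\xi$ lie in $\Lambda'$. Since $a^x\ge0$,
\begin{equation}\label{eq:young}
\tilde P_x\cdot a^x\tilde P_x\ge2\Xi\,\xi_x\cdot a^x\tilde P_x-\Xi^2\,\xi_x\cdot a^x\xi_x.
\end{equation}
Let $J_x=(a^x-\ah_L^\delta)\xi_x$ and $n=\sqrt M$. For large $N$ we have $|\Lambda_N|\le\exp(n^{1/4})$. So Lemma~\ref{lem:mom}(a) and \eqref{eq:lln} give
\[
\|J\|\le L^C,\qquad \|\rho_nJ\|\le L^C(n^{-1/4}+n/N).
\]
Moreover $\|P-\rho_nP\|\le Cn/M$ and $\|\xi-\rho_n\xi\|\le Cn/N$. With \eqref{eq:freeze}, for $\gamma$ large enough,
\[
\E|\la J,\tilde P\ra|\le\|J\|\,\|\tilde P-\rho_nP\|+\|\rho_nJ\|\,\|P\|=o(1).
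\]
In the same way $\E|\la J,\xi\ra|=o(1)$. Since $\ah_L^\delta\to\ah$, we conclude from \eqref{eq:cut}, \eqref{eq:liminf} and \eqref{eq:young} that
\begin{equation}\label{eq:almost}
\E\Gamma\ge\E\Big[2\Xi\la\ah\xi,P\ra-\Xi^2\int\nabla_cv\cdot\ah\nabla_cv\Big]-o(1).
\end{equation}

\emph{Step 6: the continuum problem.} Let $\mathcal H$ be the closure of $\{\nabla_cv:v\in C_c^\infty(D)\}$ in $L^2(\R^d;\R^d)$. Let $\xi^*\in\mathcal H$ be the maximizer in the definition of $\sigma^2$. Then $g-\ah\xi^*\perp\mathcal H$ and $\sigma^2=\int\xi^*\cdot\ah\xi^*$. Choose $v$ with $\|\nabla_cv-\xi^*\|_{L^2}\le\eps$.

Consider any lattice functions $f_N$ supported in $\Lambda_N+B_{2\sqrt N}$ with $|\nabla f_N|\le1$. Every weak $L^2$ limit point of $N^{d/2}\nabla f_N(\lfloor N\cdot\rfloor)$ belongs to $\mathcal H$. If $D=\R^d$, this holds because the limit is curl-free. If $D$ is bounded, the limit is the gradient of an $H^1$ function vanishing outside $\overline D$, and such a function lies in $H_0^1(D)$ because $D$ is Lipschitz. Hence
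\[
\limsup_N|\la g_N-\ah\xi,\nabla f_N\ra|\le C\eps.
\]
The sequence $(f_N)$ was arbitrary, and $P=\nabla\rho_M\rho_\ell u$. Therefore
\[
\E|\la g_N-\ah\xi,P\ra|\le(C\eps+o(1))\|P\|.
\]
Finally, \eqref{eq:bounds} gives
\[
\E|\la g_N,P-\nabla u\ra|\le|g_N-\rho_M\rho_\ell g_N|\,\|\nabla u\|\le CM\sqrt\ell/N=o(1).
\]
With \eqref{eq:cut}, this shows that $\E|\la\ah\xi,P\ra-\Gamma|\le C\eps+o(1)$. Insert this in \eqref{eq:almost} and let $\eps\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:clt}}
Lemma~\ref{lem:upper} with $\Xi=1$ gives $\limsup\E\Gamma\le\sigma^2$. With Lemma~\ref{lem:lower} this shows that $\E\Gamma\to\sigma^2$.

Next let $\Xi=1+\eps$ on $\{\Gamma\ge\sigma^2\}$ and $\Xi=1-\eps$ elsewhere. Then
\[
\E[2\Xi\Gamma-\Xi^2\sigma^2]=2\E\Gamma-\sigma^2+2\eps\,\E|\Gamma-\sigma^2|-\eps^2\sigma^2.
\]
Lemma~\ref{lem:upper} yields $\limsup\E|\Gamma-\sigma^2|\le\eps\sigma^2/2$ for every $\eps\in(0,1)$. So $\Gamma\to\sigma^2$ in $L^1$.

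Let $\phi_N(t)=\E\e^{\mathrm itX}$. By \eqref{eq:hs},
\[
\phi_N'(t)=\mathrm i\,\E[X\e^{\mathrm itX}]=-t\,\E[\Gamma\e^{\mathrm itX}]=-t\sigma^2\phi_N(t)+o(1),
\]
locally uniformly in $t$. Since $\phi_N(0)=1$, it follows that $\phi_N(t)\to\e^{-\sigma^2t^2/2}$.\qed

\end{document}
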